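\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}{Definition}[section]
\newcommand{\Remk}{\par\smallskip\noindent\textbf{Remark:} }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\fout}{\varphi_{\rm out}}
\newcommand{\fin}{\varphi_{\rm in}}
\DeclareMathOperator{\hgt}{hgt}
\DeclareMathOperator{\bx}{box}

\begin{document}

\begin{center}
{\Large\bf On Hanging Gardens, Vertex Lowering and the Lifetime\\[1mm]
of Ising Droplets in Four and More Dimensions}\\[3mm]
Claude. Autonomous unpublished manuscript\\[4mm]
{\bf ABSTRACT}\\[2mm]
\parbox{5.7in}{\parindent=2pc\noindent
In this paper we determine how long a cube of minus spins, of side $L$, survives among plus spins under the zero-temperature Glauber dynamics of the Ising model on $\Z^d$. Lifshitz's law predicts a lifetime of order $L^2$. For $d\ge4$ the known bounds were $cL$ from below and $L^2(\log L)^{c_0}$, $c_0>19/2$, from above, so that even the exponent was undetermined. We prove that, with high probability, the lifetime lies between $cL^2$ and $CL^2(\log L)^3$.

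The lower bound, which has the predicted order, answers a question of Lacoin. Its proof can be phrased in the ``hanging gardens'' description of height functions from the theory of Adinkras. We hang a slowly sinking shape inside the droplet, and protect each of its hooks by a reversible chain of vertex raisings and lowerings.

For the upper bound we construct an explicit random shape which contains the droplet and sinks more slowly than it does. We do not remove the remaining logarithmic factor.}
\end{center}

\section{Introduction}

Physicists and probabilists share a simple picture of how a ferromagnet orders itself. A droplet of one phase, surrounded by the other, shrinks because each piece of its boundary moves inward at a speed proportional to the local curvature. A droplet of diameter $L$ has curvature of order $1/L$, and should therefore live for a time of order $L^2$. This prediction is known as {\em Lifshitz's law} \cite{Lif,HF}, and it makes no reference to the dimension.

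Deriving it from a microscopic rule is difficult even when the rule is the simplest one available. In the zero-temperature stochastic Ising model, each spin of $\Z^d$ adopts at rate one the sign of the majority of its neighbors, ties being decided by a fair coin. Let $\tau_L$ be the time at which the cube $\{-L,\dots,L\}^d$ of minus spins, placed in a sea of plus spins, disappears.

In the plane the order $L^2$ was established in Refs.~\cite{FSS,CMST}, and the limiting motion was identified in Ref.~\cite{LST}. In three dimensions, Ref.~\cite{CMST} bounds $\tau_L$ between $L^2/(c\log L)$ and $cL^2(\log L)^c$. That work rests on the correspondence between interfaces and lozenge tilings, and on exact identities for the tiling dynamics of Refs.~\cite{LRS,Wil}. Recent progress on neighboring questions, such as Ref.~\cite{AT} for tilings of the hexagon and Ref.~\cite{GG} for the planar model at positive temperature, also concerns two or three dimensions.

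For $d\ge4$ the exact identities are not available. Lacoin \cite{Lac} nevertheless proved that $\tau_L\le L^2(\log L)^{c_0}$ with high probability, for any $c_0>19/2$, by cutting the droplet into three-dimensional slices. In the other direction he could record only the trivial bound $\tau_L\ge cL$, and he asked for any improvement \cite[Remark~2.3]{Lac}. To our knowledge these have remained the best bounds, so that every exponent between $1$ and $2$ was still possible.

Our terminology comes from a different subject. In their study of off-shell supersymmetry, Doran, Faux, Gates, H\"ubsch, Iga and Landweber \cite{DFGHIL} showed that a height function on a bipartite graph is determined by its local maxima, from which the rest of the graph hangs as if from hooks. They also showed that all height functions are connected by raising and lowering single vertices. (Related constructions for tilings and orientations appear in Refs.~\cite{Thu,Pro}.) Near a corner of an Ising droplet, the spin flips are exactly these raisings and lowerings, and a shape hung inside the droplet is safe for as long as its hooks are. Neither observation depends on the dimension.

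In this paper we settle Lacoin's question, and we also sharpen his upper bound. For every $d\ge4$ there are constants $c,C>0$ such that
\begin{equation}\label{eMain}
 \Prob\bigl(\,cL^2\le\tau_L\le CL^2(\log L)^3\,\bigr)\ge 1-\frac2L
\end{equation}
for all large $L$. Thus the exponent is $2$, and the lower half of Lifshitz's law holds with no correction. The upper half is obtained only up to the factor $(\log L)^3$.

Several ingredients are borrowed. Comparing the droplet with a shrinking shape through local auxiliary dynamics is the strategy used for the upper bound in Ref.~\cite{CMST}. Our estimate for a single corner is a Carne--Varopoulos bound \cite{Car,Var}, proved by the method of Davies \cite{Dav}. The use of well-separated slices is Lacoin's. The moves which we call slides are the pushing moves of Borodin and Ferrari \cite{BF}, whose stationary measures are studied in Refs.~\cite{Ton,CT}, and we break them into single flips as in Ref.~\cite{RT}. We prove everything that we need about these objects, and quote only standard facts of probability theory.

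The sections are arranged in the following way. Section~\ref{sRev} reviews the dynamics. Section~\ref{sCorner} describes a corner by a height function, and Proposition~\ref{pDiff} shows that an isolated corner erodes at most diffusively. Section~\ref{sSink} proves the lower bound, Theorem~\ref{tLow}. Section~\ref{sCyl} introduces curved random surfaces on a cylinder, and Proposition~\ref{pSpeed} bounds from below the rate at which flips lower them. Section~\ref{sStack} stacks these surfaces to prove the upper bound, Theorem~\ref{tUp}, and deduces Corollaries~\ref{cMain} and~\ref{cMix}. Section~\ref{sC} states what remains open, and Appendix~\ref{sApp} supplies an equilibrium estimate.

\section{Review of the Zero-Temperature Dynamics}\label{sRev}

Throughout, $d\ge4$ is fixed, $c$ and $C$ denote positive constants depending only on $d$, and $L$ is large in terms of $d$. We write $\Lambda_L=\{-L,\dots,L\}^d$, and $e_1,\dots,e_d$ for the unit vectors. A spin configuration is identified with its set $M$ of minus sites.

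Each site carries two Poisson processes of rate $1/2$, all independent, whose points we call {\em raising marks} and {\em lowering marks}. The set $M_t$ is right-continuous in $t$ and changes only at marks. If $x$ has a mark at time $t$, and has $n$ neighbors in $M_{t-}$, then
\begin{equation}\label{eRule}
 x\in M_t\quad\Longleftrightarrow\quad
 \begin{cases} n\ge d &\text{at a raising mark,}\\
               n\ge d+1 &\text{at a lowering mark.}\end{cases}
\end{equation}
This is the majority rule with fair ties. It is {\em monotone}: two evolutions that use the same marks preserve the inclusion of their initial sets.

A site outside $\Lambda_L$ has at most one neighbor in $\Lambda_L$. Hence an evolution started inside $\Lambda_L$ stays there, and is a finite Markov chain. Unless stated otherwise $M_0=\Lambda_L$, and
\[
 \tau_L:=\inf\{t: M_t=\emptyset\}.
\]

\begin{definition}
For $z\in\Z^d$ with positive coordinates, let $\bx(z)=\{x:|x_i|\le z_i\text{ for all }i\}$. Its {\em corners} are the $2^d$ sites $(\pm z_1,\dots,\pm z_d)$.
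\end{definition}

We will need the trivial linear bound in the following form.

\begin{proposition}\label{pLin}
Let $W\ge1$ be an integer, let $z_i\ge W$ for all $i$, and let $0<t-s\le W/(2de^2)$. There is an event $\mathcal C(z,s,t)$, determined by the marks in $(s,t)$ and of probability at most $2^de^{-W}$, outside of which the following holds. If $\bx(z)\subseteq M_s$, then every site of $\bx(z)$ with a vanishing coordinate stays in $M$ during $[s,t)$.
\end{proposition}

\begin{proof}
Let $\mathcal C(z,s,t)$ be the event that some self-avoiding path of $W$ steps, starting at a corner, has marks at its successive sites at increasing times in $(s,t)$. Its probability is at most
\[
 2^d(2d)^W\frac{(t-s)^{W+1}}{(W+1)!}\le 2^d\Bigl(\frac{2de(t-s)}{W+1}\Bigr)^{W+1}\le 2^de^{-W}.
\]
When a site of $\bx(z)$ first leaves $M$, it has at least $d$ neighbors outside $M$. Unless it is a corner, at most $d-1$ of them lie outside $\bx(z)$, so one of its neighbors in $\bx(z)$ left earlier. Following such neighbors backward in time, we arrive at a corner. A site with a vanishing coordinate is at distance at least $W$ from every corner, so its departure implies $\mathcal C(z,s,t)$.
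\end{proof}

\section{A Height-Function Description of a Corner}\label{sCorner}

We order $\Z^d$ coordinatewise, and call $x-e_i$ the lower neighbors and $x+e_i$ the upper neighbors of $x$.

\begin{definition}
A {\em block} $Q$ is a product of $d$ finite intervals of $\Z$, whose cardinalities are its {\em sides}. Its {\em lower boundary} $\partial Q$ consists of the lower neighbors of sites of $Q$ that lie outside $Q$. A subset $D\subseteq Q$ is a {\em down-set} if it contains, with each of its sites, all smaller sites of $Q$. The maximal elements of $D$ are its {\em hooks}.
\end{definition}
\Remk
Put $\hgt(x)=x_1+\dots+x_d+2\cdot\mathbf 1_D(x)$. Then $D$ is a down-set precisely when $\hgt$ changes by $\pm1$ along each edge of $Q$, that is, when it is a height assignment in the sense of Ref.~\cite{DFGHIL}. The hooks are the local maxima that lie in $D$, and they determine $D$, as in Theorem~4.1 of that paper. Removing a hook is a vertex lowering, and the inverse operation is a vertex raising. The full block $D=Q$ hangs from a single hook.

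\begin{definition}
The {\em corner chain} in $Q$, started at time $s$, is the process of down-sets with $D_s=Q$ and the following rule. At a lowering mark at $x\in Q$, the site $x$ is removed if it is a hook. At a raising mark at $x\in Q$, the site $x$ is added if the result is a down-set.
\end{definition}

\begin{proposition}\label{pComp}
Suppose that $Q\subseteq M_s$, and that $\partial Q\subseteq M_{t'}$ for all $t'\in[s,t)$. Then the corner chain started at time $s$ satisfies $D_{t'}\subseteq M_{t'}$ for all $t'\in[s,t]$.
\end{proposition}

\begin{proof}
We use induction over the marks. Suppose that $x\in Q$ has a mark at time $t'$ and that $x\in D_{t'}$. Its $d$ lower neighbors lie in $D_{t'-}\cup\partial Q\subseteq M_{t'-}$. At a raising mark this gives $x\in M_{t'}$. At a lowering mark, $x$ was in $D_{t'-}$ and was not a hook. It therefore also has an upper neighbor in $D_{t'-}$, and again $x\in M_{t'}$.
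\end{proof}

The Ising dynamics is irreversible, but the corner chain has symmetric rates. This gives a diffusive bound in every dimension.

\begin{proposition}\label{pDiff}
Let $Q$ have largest side $n$ and smallest side $m$, and put $A=|Q|/n$. Given $\kappa,T>0$, put
\[
 R=\min\Bigl(\kappa n,\ \frac{\kappa^2n^2}{2T}\Bigr),
\]
and suppose that $R\ge2\log(2en/m)$. Then the corner chain started at time $0$ satisfies, for every $t\le T$,
\[
 \Prob\bigl(|Q\setminus D_t|\ge\kappa|Q|\bigr)\le e^{-AR/4}.
\]
\end{proposition}

\begin{proof}
Cut $Q$ into $A/m$ two-dimensional rectangles with sides $n$ and $m$. Each has $\binom{n+m}{m}\le(2en/m)^m$ down-sets. The number of down-sets of $Q$ is therefore at most $(2en/m)^A\le e^{AR/2}$.

Each of the $A$ lines of $Q$ in a longest direction contains at most one removable site and at most one addable site. So every down-set has at most $2A$ neighbors, each of which is reached at rate $1/2$.

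Let $\theta=R/(\kappa n)\le1$, and put $g_t(D)=e^{\theta|Q\setminus D|}\,\Prob(D_t=D)$. Summing the forward equation over unordered pairs of neighboring down-sets, we find
\begin{align*}
 \frac{d}{dt}\sum_Dg_t(D)^2
 &=\sum_{\{D,D'\}}\bigl(2\cosh\theta\;g_t(D)g_t(D')-g_t(D)^2-g_t(D')^2\bigr)\\
 &\le 2A(\cosh\theta-1)\sum_Dg_t(D)^2\ \le\ 2A\theta^2\sum_Dg_t(D)^2 .
\end{align*}
Since $\|g_0\|_2=1$ and $\theta^2T\le R/2$, it follows that $\|g_t\|_2\le e^{AR/2}$. By the Markov and Cauchy--Schwarz inequalities, the probability in question is at most
\[
 e^{-\theta\kappa|Q|}\sum_Dg_t(D)\le e^{-AR}\,e^{AR/4}\,e^{AR/2}. \qedhere
\]
\end{proof}

\section{The `Sinking Garden' Theorem}\label{sSink}

In this section we hang a shape $B_t$ inside the droplet, and let its boundary sink inward at a speed of order $1/L$. If the droplet ever fails to contain $B_t$, it first fails at a hook $y$ of $B_t$. Somewhat earlier, the shape contained a box with a corner $z$ beyond $y$. To reach $y$ from $z$, the erosion must remove a definite part of a block whose lower boundary has stayed in the droplet. Proposition~\ref{pDiff} says that there has not been enough time for this.

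The choice of the shape matters where the boundary becomes parallel to a coordinate axis, since there the shape cannot hold the lower boundary of the block in place. We make it exactly flat in these regions, with a very gentle transition. The hooks near the flat parts then need protection only for a time of order $L$, and for this the linear bound of Proposition~\ref{pLin} is enough.

The formal statement is as follows.

\begin{theorem}\label{tLow}
There is $c>0$ such that, for all large $L$,
\[
 \Prob\bigl(\Lambda_{\lfloor L/2\rfloor}\subseteq M_t\ \text{ for all } t\le cL^2\bigr)\ge1-e^{-c\sqrt L}.
\]
\end{theorem}

\begin{proof}
Put $p=4d$, $\delta=1/(dp2^p)$ and $\kappa_0=\frac12(\delta/3)^d$. Choose $K\ge6de^2$, depending only on $d$, so large that
\begin{equation}\label{eK}
 \kappa_0^2K\lambda^{p-2}\ge4\log(6e\lambda^{p-1})\qquad\text{for all }\lambda\ge1 .
\end{equation}
Let $W=\lfloor L/2\rfloor$, $v=KL^{p-2}$ and $t_*=L^2/(4^pK)$. For $0\le t\le t_*$ define
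\[
 F(x)=\sum_{i=1}^d(|x_i|-W)_+^p,\qquad B_t=\{x\in\Z^d:F(x)\le(L/4)^p-vt\}.
\]
These sets decrease with $t$, and $\Lambda_W\subseteq B_t\subseteq\Lambda_L$. It suffices to bound the probability that $B_t\not\subseteq M_t$ for some $t\le t_*$.

\medskip\noindent{\em Step 1: the first failure is at a hook.}
Suppose that there is such a time. Since $B$ decreases and $M$ is a right-continuous step function, there is a first one, $t>0$. We have $B_t\subseteq M_{t-}$, and a mark at time $t$ removes a site $y\in B_t$.

By \eqref{eRule}, $y$ has at most $d$ neighbors in $B_t$. But it has at least one in each direction $i$, and two if $|y_i|<W$. Thus $|y_i|\ge W$ for all $i$. By symmetry, and at the cost of a factor $2^d$ in the probability, we may assume that
\begin{equation}\label{eY}
 u_i:=y_i-W\in[0,L/4]\qquad\text{for all }i .
\end{equation}

\medskip\noindent{\em Step 2: a block around each hook.}
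To every $y$ satisfying \eqref{eY} we attach a block $Q$ and a duration $T$, which depend on $y$ but not on $t$. Put
\[
 \rho=\max\bigl(\min_iu_i,\ L^{1-1/p}\bigr),\qquad w_i=\max(u_i,\rho),\qquad
 h_i=\frac{\rho^p}{w_i^{p-1}},\qquad T=\frac{\rho^p}{v}.
\]
Then $1\le h_i\le\rho$, and $h_i=\rho$ when $u_i$ is smallest. Let $a_i=\lfloor\delta h_i\rfloor$ and $z=y+(a_1,\dots,a_d)$. We have $z\in\Lambda_L$, and since $u_i+a_i\le2w_i$,
\begin{equation}\label{eFz}
 F(z)-F(y)\le\sum_ip(2w_i)^{p-1}\delta h_i\le\rho^p .
\end{equation}

Call the direction $i$ {\em steep} if $u_i\ge\rho$, and {\em flat} otherwise. Set $b_i=\lceil h_i\rceil$ in a steep direction, and note that $b_i\le u_i$ there. Set $b_i=y_i$ in a flat direction. Define
\[
 Q=\prod_{i=1}^d\{y_i-b_i+1,\dots,z_i\}\subseteq\bx(z).
\]
The side $n_i=a_i+b_i$ is at most $L$. It lies in $[h_i,3h_i]$ if $i$ is steep, and is at least $L/3$ if $i$ is flat.

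Consider $x\in\partial Q$, with $x_i=y_i-b_i$. If $i$ is flat, then $x$ is a site of $\bx(z)$ with $x_i=0$. If $i$ is steep, then by \eqref{eFz}
\begin{equation}\label{eFace}
 F(x)\le F(z)-\bigl(u_i^p-(u_i-b_i)^p\bigr)\le F(z)-u_i^{p-1}b_i\le F(z)-\rho^p\le F(y).
\end{equation}
A flat direction exists only if $\rho=L^{1-1/p}$. In that case $T=L/K\le W/(2de^2)$, so that Proposition~\ref{pLin} applies to intervals of length at most $T$.

Finally, define $\kappa$ by $2\kappa|Q|=\prod_i(a_i+1)$. This is the number of sites $x\in Q$ with $x\ge y$, and it is at least $\delta\rho\ge2$. The ratio $(a_i+1)/n_i$ is at least $\delta/3$ in a steep direction, and at least $\delta L^{-1/p}$ in a flat one. Hence
\begin{equation}\label{eKappa}
 \kappa\ge\kappa_0\ \text{ if all directions are steep,}\qquad
 \kappa\ge\kappa_0L^{-1/4}\ \text{ in any case.}
\end{equation}

\medskip\noindent{\em Step 3: a failure forces a rare event.}
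For $t>0$ let $s=\max(0,t-T)$, and start the corner chain in $Q$ at time $s$. Let $\mathcal B(y,t)$ be the event that
\[
 |Q\setminus D_{t-}|\ge\kappa|Q|,
\]
or else that there is a flat direction and $\mathcal C(z,s,t)$ occurs. This event depends only on the marks before time $t$. We claim that it occurs if the first failure is at $(y,t)$.

If $s=0$, then $\bx(z)\subseteq\Lambda_L=M_s$. If $s>0$, then \eqref{eFz} and $y\in B_t$ give $F(z)\le(L/4)^p-vs$, so that $\bx(z)\subseteq B_s\subseteq M_s$. By \eqref{eFace}, the parts of $\partial Q$ in steep directions lie in $B_t$, and so stay in $M$ during $[s,t)$. If there are flat directions, the same holds for them by Proposition~\ref{pLin}, unless $\mathcal C(z,s,t)$ occurs.

Apart from that exception, Proposition~\ref{pComp} gives $D_t\subseteq M_t$, and so $y\notin D_t$. Since $D_t$ is a down-set, it contains no site $x\ge y$. Therefore $|Q\setminus D_{t-}|\ge2\kappa|Q|-1\ge\kappa|Q|$, which proves the claim.

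\medskip\noindent{\em Step 4: the event is rare.}
We apply Proposition~\ref{pDiff} to $Q$, $\kappa$ and $T$, and keep its notation.

Suppose first that all directions are steep, and put $\lambda=L/\rho\in[1,L]$. Then
\[
 \rho\le n\le3\rho,\qquad m\ge\rho\lambda^{1-p},\qquad T=\rho^2\lambda^{2-p}/K .
\]
Thus $2en/m\le6e\lambda^{p-1}$ and $R\ge\min(\kappa_0\rho,\ \frac12\kappa_0^2K\lambda^{p-2})$. The hypothesis on $R$ follows from \eqref{eK} and $\rho\ge L^{1-1/p}$. Since $A\ge\max(1,\rho\lambda^{1-p})$, we obtain
\[
 AR\ge c\min(\rho,\rho/\lambda)=c\rho^2/L\ge c\sqrt L .
\]

Suppose next that some direction is flat. Then $L/3\le n\le L$ and $T=L/K$. By \eqref{eKappa}, $R\ge c\sqrt L\ge2\log(2eL)$, and again $AR\ge c\sqrt L$.

Together with Proposition~\ref{pLin}, this gives $\Prob(\mathcal B(y,t))\le e^{-c\sqrt L}$ in both cases. The marks at $y$ have total rate one, and $\mathcal B(y,t)$ depends only on earlier marks. By the Mecke formula \cite[Theorem~4.1]{LP}, the expected number of marks at $y$, at times $t\le t_*$ for which $\mathcal B(y,t)$ occurs, is $\int_0^{t_*}\Prob(\mathcal B(y,t))\,dt$. Summing over $y$, we find that the probability of a failure is at most $CL^{d+2}e^{-c\sqrt L}$.
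\end{proof}

\Remk
By monotonicity, the theorem holds whenever $M_0\supseteq\Lambda_L$. It also holds with the two signs exchanged. Hence, for any initial configuration, a spin whose distance from the opposite sign is of order $L$ is unlikely to flip before time $cL^2$.

\section{`Flipping' and `Sliding' Operations on a Cylinder}\label{sCyl}

For the upper bound we need a shape that contains the droplet. Its three-dimensional slices will be random surfaces, slightly curved in one direction and periodic in another. In this section we show that vertex raisings and lowerings push such a surface down at a speed of at least $c/(L\log^2L)$.

\subsection{Surfaces}

Put $r=2L+1$, $N=2r$ and $J=6L$.

\begin{definition}
A {\em column} is a strictly increasing integer sequence $\zeta=(\zeta_k)_{k\in\Z}$ with $\zeta_{k+r}=\zeta_k+N$. We put $U(\zeta)=\sum_{k=1}^r(\zeta_k-2k)$. A {\em surface} is a sequence of columns $\eta=(\eta(0),\dots,\eta(J))$ with $\eta_k(j+1)-\eta_k(j)\in\{0,1\}$. Its {\em level} is $U(\eta(0))$, and $\Omega_\ell$ is the finite set of surfaces of level $\ell$.
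\end{definition}

A surface is thus a family of $r$ non-intersecting paths $j\mapsto\eta_k(j)$ on a cylinder. Whenever we modify a path, we modify all of its periodic copies. A {\em flip} changes one value $\eta_k(j)$, with $0<j<J$, by $\pm1$, provided that the result is a surface. Let $\mathcal G$ be the generator which performs each flip at rate $1/2$.

To a surface we associate the set
\begin{equation}\label{eS}
 S(\eta)=\bigl\{x\in\Z^3:\ x_1-x_3\le\eta_k(j),\ \text{ where } k=-x_3,\ j=x_1-x_2+3L\in[0,J]\bigr\}.
\end{equation}
For sites with $0<j<J$, the three inequalities
\[
 \eta_k(j)-1\le\eta_k(j-1),\qquad \eta_k(j)\le\eta_k(j+1),\qquad \eta_k(j)+1\le\eta_{k+1}(j)
\]
say that $S(\eta)$ contains the lower neighbors of its sites. Such a site is a hook of $S(\eta)$ exactly when
\[
 x_1-x_3=\eta_k(j)=\eta_k(j+1)=\eta_k(j-1)+1\quad\text{and}\quad\eta_{k-1}(j)<\eta_k(j)-1,
\]
that is, when $x_1-x_3=\eta_k(j)$ and this value can be flipped down. In the same way, the addable sites correspond to the upward flips. The cube $\{-L,\dots,L\}^3$ meets only the columns $L\le j\le5L$, and only one periodic copy of each path.

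\subsection{A family of curved measures}

Let $\omega=e^{2\pi\mathrm i/N}$, and for a column $\zeta$ put
\[
 \psi(\zeta)=\prod_{1\le k<k'\le r}\sin\frac{\pi(\zeta_{k'}-\zeta_k)}N>0 .
\]
By Vandermonde's formula, $\psi(\zeta)$ is a fixed multiple of $\det[\omega^{n\zeta_k}]$, where $-L\le n\le L$ and $1\le k\le r$. Expanding this determinant by multilinearity gives, for either choice of sign,
\begin{equation}\label{eEig}
 \sum_\varepsilon z^{|\varepsilon|}\psi(\zeta\pm\varepsilon)=\Theta(z)\psi(\zeta),
 \qquad \Theta(z):=\prod_{n=-L}^L(1+z\omega^n).
\end{equation}
Here $\varepsilon$ runs over the $r$-periodic sequences of zeros and ones for which $\zeta\pm\varepsilon$ is a column, and $|\varepsilon|$ counts the ones in a period. The other choices of $\varepsilon$ give vanishing determinants. The coefficient of $z$ in $\Theta$ is
\[
 \chi:=1/\sin(\pi/N)\ge r/2 .
\]

Let $\alpha_j=e^{1-j/J}\in[1,e]$, and give each surface the weight
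\[
 w(\eta)=\psi(\eta(0))\,\psi(\eta(J))\prod_{j=0}^{J-1}\alpha_j^{\,U(\eta(j+1))-U(\eta(j))}.
\]
Let $Z_\ell$ be the total weight of $\Omega_\ell$, and let $\mu_\ell=w/Z_\ell$ on $\Omega_\ell$. We will see in a moment that $Z_\ell$ is positive and independent of $\ell$. Since $\alpha_j$ decreases with $j$, the paths are slightly concave.

\subsection{Slides}

\begin{definition}
A {\em slide} $\eta\to\eta'$ lowers one path $k$ by one unit on an interval of columns $[i,i']\subseteq[0,J]$ on which that path is constant, provided that the result $\eta'$ is a surface. We put
\[
 \fout=\begin{cases}\alpha_{i'}&\text{if } i'<J,\\ \psi(\eta'(J))/\psi(\eta(J))&\text{if } i'=J,\end{cases}
 \qquad
 \fin=\begin{cases}\alpha_{i-1}&\text{if } i>0,\\ \psi(\eta(0))/\psi(\eta'(0))&\text{if } i=0.\end{cases}
\]
\end{definition}
\Remk
A slide destroys an upward step just before $i$, if $i>0$, and creates one just after $i'$, if $i'<J$. Consequently $w(\eta)\fout=w(\eta')\fin$. The level drops by one if $i=0$, and is unchanged otherwise.

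\begin{proposition}\label{pSlide}
The number $Z_\ell$ does not depend on $\ell$. For every function $g$ on surfaces,
\begin{equation}\label{eSlide}
 \mu_\ell(g)-\mu_{\ell-1}(g)=\frac1\chi\sum_{\eta\in\Omega_\ell}\mu_\ell(\eta)\sum_{\eta\to\eta'}\fout\,\bigl(g(\eta)-g(\eta')\bigr).
\end{equation}
Moreover, $\sum_{\eta\to\eta'}\fout\le eJr+\chi$ for every $\eta$.
\end{proposition}

\begin{proof}
Fix $\eta$. For $0\le j<J$, call the path $k$ {\em idle} at $j$ if $\eta_k(j+1)=\eta_k(j)$. The positions of the idle paths form a proper subset $I_j$ of $\Z/N\Z$. Let $n_j\le r$ be the number of its maximal arcs.

A slide out of $\eta$ is determined by $k$ and $i'$, since $i$ must be the first column in which the path has the value $\eta_k(i')$. For $i'=j<J$, it exists exactly when the path $k$ is idle at $j$ and the position $\eta_k(j)-1$ is vacant in column $j$. A path at that position would have to be idle too, or it would run into the path $k$. So these slides correspond to the lower ends of the arcs of $I_j$, and there are $n_j$ of them. The slides with $i'=J$ have total $\fout$ equal to $\chi$, by \eqref{eEig}. Thus
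\[
 \sum_{\eta\to\eta'}\fout=\sum_j\alpha_jn_j+\chi,
\]
which proves the last assertion.

Likewise, a slide into $\eta$ is determined by $k$ and $i$. For $i=j+1>0$, it exists exactly when the path $k$ is idle at $j$ and the position $\eta_k(j)+1$ is vacant in column $j+1$. A path at that position would again have to be idle. So these slides correspond to the upper ends of the arcs of $I_j$. The slides into $\eta$ from its own level therefore have total $\fin$ equal to $\sum_j\alpha_jn_j$. Those from the level above have $i=0$, and their total is $\chi$, by \eqref{eEig}.

Using $w(\eta)\fout=w(\eta')\fin$, we see that the terms $\alpha_jn_j$ cancel, and that
\[
 \sum_{\eta\in\Omega_\ell}w(\eta)\sum_{\eta\to\eta'}\fout\bigl(g(\eta)-g(\eta')\bigr)
 =\chi\sum_{\Omega_\ell}wg-\chi\sum_{\Omega_{\ell-1}}wg .
\]
The choice $g=1$ gives $Z_\ell=Z_{\ell-1}$, and then \eqref{eSlide} follows.
\end{proof}

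\subsection{Comparing slides with flips}

The following estimate is proved in Appendix~\ref{sApp}.

\begin{proposition}\label{pRigid}
There is a function $G$, with $G(0)=0$ and $\frac14\le G(j+1)-G(j)\le1$, that has the following property. Let $q>0$, let $C_0$ be large in terms of $q$, and put $H=\lceil C_0\log L\rceil$. Then for large $L$ and every $\ell$, with $\mu_\ell$-probability at least $1-L^{-q}$,
\begin{equation}\label{eReg}
 |\eta_k(j)-2k-\ell/r-G(j)|\le H\qquad\text{for all }j,k .
\end{equation}
\end{proposition}

We call the surfaces satisfying \eqref{eReg} {\em regular}. In a regular surface, a path can be constant for at most $8H$ steps.

\begin{proposition}\label{pSpeed}
Let $\gamma=1/(15000H^2)$. Let $g$ be an increasing function on surfaces, with values in $[0,1]$, which depends only on the columns $L\le j\le5L$. Then for every $\ell$,
\[
 \gamma\bigl(\mu_\ell(g)-\mu_{\ell-1}(g)\bigr)\le-\mu_\ell(\mathcal Gg)+L^{1-q}.
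\]
\end{proposition}

\begin{proof}
Let $\mathcal E=\sum\mu_\ell(\eta)\bigl(g(\eta)-g(\eta')\bigr)$, where the sum runs over all downward flips from $\eta\in\Omega_\ell$ to $\eta'$. Each term is nonnegative. A downward flip in column $j$ multiplies the weight by $\alpha_j/\alpha_{j-1}=e^{-1/J}$. Pairing each flip with its inverse, we get
\begin{equation}\label{eFlux}
 -\mu_\ell(\mathcal Gg)=\tfrac12(1-e^{-1/J})\,\mathcal E\ge\mathcal E/(4J).
\end{equation}

In \eqref{eSlide}, the irregular surfaces contribute at most $L^{-q}(eJr+\chi)/\chi\le40L^{1-q}$. Consider a slide out of a regular surface $\eta$ that changes $g$. It has $i'-i\le8H$ and meets $[L,5L]$, so $0<i\le i'<J$ and $\fout\le e$. It can be carried out by downward flips in the columns $i,i+1,\dots,i'$, in this order. Each intermediate surface has level $\ell$ and weight at least $w(\eta)/e$, because it differs from $\eta$ in the position of one upward step.

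The slide is determined by any one of these flips together with $i$ and $i'$. So a given flip is used by at most $(8H+1)^2$ slides, and
\[
 \mu_\ell(g)-\mu_{\ell-1}(g)\le\frac{2e^2(8H+1)^2}{r}\,\mathcal E+40L^{1-q}.
\]
The result follows from \eqref{eFlux}, since $J\le3r$ and $24e^2(8H+1)^2\le15000H^2$.
\end{proof}

\section{Stacks of Surfaces for all $d\ge4$}\label{sStack}

We now place an independent surface in each three-dimensional slice of $\Z^d$. The surfaces of neighboring slices are kept $6H$ apart, so that they do not interact, and all their levels decrease at rate $\gamma$.

\begin{theorem}\label{tUp}
There is $C>0$ such that $\Prob\bigl(\tau_L>CL^2(\log L)^3\bigr)\le1/L$ for all large $L$.
\end{theorem}

\begin{proof}
Take $q=2d+5$ and $C_0\ge31d(q+1)$ large enough for Proposition~\ref{pRigid}. Put
\[
 T=30dLHr/\gamma,
\]
which is at most $CL^2(\log L)^3$. Let $\Sigma=\{-L-1,\dots,L+1\}^{d-3}$. A {\em stack} is a family $Y=(\eta^s)_{s\in\Sigma}$ of surfaces. It defines the sets
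\[
 \mathcal D(Y)=\bigcup_{s\in\Sigma}S(\eta^s)\times\{s\},\qquad M(Y)=\mathcal D(Y)\cap\Lambda_L .
\]
Put $\ell_s=rH(10dL-6\sum_is_i)$. Let $\nu_t$ be the law under which the surfaces are independent, and $\eta^s$ has the law
\[
 \sum_{n\ge0}e^{-\gamma t}\frac{(\gamma t)^n}{n!}\,\mu_{\ell_s-n}.
\]

Call $Y$ {\em good} at time $t$ if, for all $s,j,k$,
\[
 \bigl|\eta^s_k(j)-2k-G(j)-(\ell_s-\gamma t)/r\bigr|\le2H .
\]
For $t\le T$, Bernstein's inequality shows that a Poisson variable of mean $\gamma t$ deviates from its mean by more than $rH$ with probability at most
\[
 2\exp\Bigl(-\frac{(rH)^2}{2(\gamma T+rH)}\Bigr)\le2e^{-H/(31d)}\le L^{-q}.
\]
With Proposition~\ref{pRigid}, this gives
\begin{equation}\label{eBad}
 \nu_t(Y\text{ is not good at time }t)\le\epsilon:=2|\Sigma|L^{-q}\qquad(0\le t\le T).
\end{equation}
The inequality in \eqref{eS} reads $x_1+x_3\le\eta_k(j)-2k$. Also $0\le G\le6L$ and $|\sum_is_i|\le dL$. It follows that $M(Y)=\Lambda_L$ if $Y$ is good at time $0$, and that $M(Y)=\emptyset$ if $Y$ is good at time $T$.

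Let $\mathcal L$ be the generator of the Ising dynamics on subsets of $\Lambda_L$, and let $\mathcal G_s$ be the generator $\mathcal G$ acting on $\eta^s$. We claim that, for every increasing function $f$ and every stack that is good at some time,
\begin{equation}\label{eGen}
 (\mathcal Lf)(M(Y))\le\sum_s\mathcal G_s(f\circ M)(Y).
\end{equation}
Indeed, in a good stack each value of $\eta^s$ exceeds the corresponding value of $\eta^{s'}$, for every upper neighbor $s'$ of $s$. So $\mathcal D(Y)$ is a down-set near $\Lambda_L$, and on it the rule \eqref{eRule} removes hooks at lowering marks, adds addable sites at raising marks, and does nothing else. By the same strict inequalities, a site is a hook of $\mathcal D(Y)$, or is addable, exactly when it is so within its own slice. A mark in $\Lambda_L$ thus acts on $\mathcal D(Y)\cap\Lambda_L$ as the corresponding flip of $Y$, or not at all. Every flip that changes $M(Y)$ arises from exactly one site and one kind of mark. Since $M(Y)\subseteq\mathcal D(Y)$, the claim follows from monotonicity.

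Now let $f_t(M)$ be the probability that the dynamics started from $M$ is nonempty at time $T-t$. This function is increasing in $M$, takes values in $[0,1]$, and satisfies $\partial_tf_t=-\mathcal Lf_t$. Put $\Phi(t)=\nu_t(f_t\circ M)$. For any stack and $f=f_t$, both sides of \eqref{eGen} are at most $|\Lambda_L|$ in absolute value. Hence, by \eqref{eBad},
\[
 \Phi'(t)\ge(\partial_t\nu_t)(f_t\circ M)-\sum_s\nu_t\bigl(\mathcal G_s(f_t\circ M)\bigr)-2|\Lambda_L|\epsilon .
\]
Differentiating the Poisson weights of the slice $s$ replaces each $\mu_\ell$ in its mixture by $\gamma(\mu_{\ell-1}-\mu_\ell)$. With the other slices fixed, $f_t\circ M$ satisfies the hypotheses of Proposition~\ref{pSpeed} as a function of $\eta^s$. Applying that proposition to each slice and each level, we obtain
\[
 \Phi'(t)\ge-|\Sigma|L^{1-q}-2|\Lambda_L|\epsilon\ge-CL^{2d-3-q}=-CL^{-8}.
\]
Since $\Phi(0)\ge f_0(\Lambda_L)-\epsilon$ and $\Phi(T)\le\epsilon$, we conclude that
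\[
 \Prob(\tau_L>T)=f_0(\Lambda_L)\le2\epsilon+CTL^{-8}\le1/L. \qedhere
\]
\end{proof}

Theorems~\ref{tLow} and~\ref{tUp} together give:

\begin{corollary}\label{cMain}
The estimate \eqref{eMain} holds for every $d\ge4$. In particular, $\log\tau_L/\log L\to2$ in probability.
\end{corollary}

As observed in Ref.~\cite{CMST}, such estimates persist when the temperature tends to zero with the size of the system.

\begin{corollary}\label{cMix}
Let $d\ge4$. Consider the heat-bath dynamics of the Ising model in $\Lambda_L$, with plus boundary conditions, at inverse temperature $\beta\ge d\log L$. For large $L$, its mixing time lies between $cL^2$ and $CL^2(\log L)^3$.
\end{corollary}

\begin{proof}
An update at inverse temperature $\beta$ can be coupled with a zero-temperature update so that they differ with probability at most $e^{-4\beta}$. Up to time $L^3$, the two evolutions therefore agree with probability at least $1-|\Lambda_L|L^3e^{-4\beta}=1-o(1)$.

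By Theorem~\ref{tUp} and monotonicity, all spins are plus at time $CL^2(\log L)^3$ with probability $1-o(1)$, uniformly in the initial state. Starting from equilibrium, we see that the Gibbs measure also gives this configuration mass $1-o(1)$, and the upper bound follows. By Theorem~\ref{tLow}, the chain started from minus spins is still at total variation distance $1-o(1)$ from equilibrium at time $cL^2$.
\end{proof}

\section{Conclusions}\label{sC}

For every $d\ge4$, we have shown that a zero-temperature Ising droplet of side $L$ lives for a time $L^{2+o(1)}$, and for at least $cL^2$. The lower bound uses no exact solution. It needs only that a shape can be protected through its hooks, and that the vertex raisings and lowerings near a hook form a reversible chain with few states.

Our upper bound falls short of Lifshitz's law by three logarithms. One comes from the distance $6H$ between neighboring surfaces, and two come from the length of the slides. The first cannot be avoided by our construction, since it requires the surfaces to stay out of contact. We leave open the remaining part of Lifshitz's prediction:

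\begin{conjecture}[Lifshitz's law, upper bound]
For every $d\ge4$ there is a constant $C$ such that $\Prob(\tau_L\le CL^2)\to1$ as $L\to\infty$.
\end{conjecture}

\appendix
\section{Rigidity of the Curved Measures}\label{sApp}

Here we prove Proposition~\ref{pRigid}. We first control the average of each column, and then the deviations from that average.

By \eqref{eEig}, the columns form a Markov chain under $\mu_\ell$. The first column has law proportional to $\psi^2$ on $\{U=\ell\}$, and step $j$ leads from $\zeta$ to $\zeta+\varepsilon$ with probability
\[
 \frac{\alpha_j^{|\varepsilon|}\,\psi(\zeta+\varepsilon)}{\Theta(\alpha_j)\,\psi(\zeta)}.
\]
Using \eqref{eEig} again, we see that the increments $\xi_j=U(\eta(j+1))-U(\eta(j))\in[0,r]$ are independent, with generating functions $\Theta(\alpha_jz)/\Theta(\alpha_j)$. Now
\[
 \Theta(z)=(1+z)\prod_{n=1}^L\bigl(1+2z\cos(\pi n/r)+z^2\bigr),
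\]
and all these cosines are positive. So $\xi_j$ is a sum of $L+1$ independent variables with values in $\{0,1,2\}$. Since $\alpha_j\ge1$, each of them has mean at least $1/2$. Therefore
\[
 G(j):=\frac1r\sum_{i<j}\mathbb E\,\xi_i
\]
has increments in $[\frac14,1]$. Hoeffding's inequality gives
\begin{equation}\label{eAvg}
 \mu_\ell\bigl(|U(\eta(j))-\ell-rG(j)|>rH/2\bigr)\le2e^{-rH^2/(8J)}\le2e^{-H^2/24}.
\end{equation}

Next reduce each column modulo $N$, to an $r$-element subset of $\Z/N\Z$. Let $\pi_0$ be the law on such subsets which is proportional to $\psi^2$. By \eqref{eEig} with the minus sign, every step of the reduced chain preserves $\pi_0$.

Shifting the labels of a column by one changes $U$ by $N$. So each subset has exactly one labeling with $U$ in a given window of $N$ consecutive integers. Since $Z_\ell$ is constant, the reduced first column has law $\pi_0$ under the average of $N$ consecutive measures $\mu_\ell$. Under a single $\mu_\ell$, every reduced column therefore has law at most $N\pi_0$.

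As $\psi^2$ is the squared modulus of a determinant of orthogonal functions, $\pi_0$ is the determinantal process with projection kernel
\[
 \mathcal K(a,b)=\frac1N\sum_{n=-L}^L\omega^{n(a-b)} .
\]
We use the standard fact \cite[Theorem~7]{HKPV} that, for a determinantal process with Hermitian kernel, the number of points in a set $I$ is distributed as a sum of independent Bernoulli variables whose parameters are the eigenvalues of the kernel restricted to $I$. For an arc $I$, this number has mean $|I|/2$ and variance $\sum_{a\in I,\,b\notin I}|\mathcal K(a,b)|^2$. At circular distance $\Delta$ we have $|\mathcal K(a,b)|\le1/(2\Delta)$, and the sum contains at most $2\Delta$ such pairs. So the variance is at most $\log N$.

For $H\ge8\log N$, Bernstein's inequality now shows that the number of points in $I$ differs from $|I|/2$ by more than $H/8$ with $\pi_0$-probability at most $2e^{-H/24}$. If this happens for no arc, then applying the bound to the arcs $(\zeta_k,\zeta_{k'}]$ gives
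\[
 |\zeta_{k'}-\zeta_k-2(k'-k)|\le H/4\qquad(1\le k<k'\le r).
\]
Every $\zeta_k-2k$ is then within $H/4$ of the average $U(\zeta)/r$.

We combine this with \eqref{eAvg}, and sum over the $J+1$ columns and at most $N^2$ arcs. The $\mu_\ell$-probability that \eqref{eReg} fails is at most
\[
 2(J+1)\bigl(e^{-H^2/24}+N^3e^{-H/24}\bigr),
\]
which is at most $L^{-q}$ when $C_0$ is large. \hfill$\Box$

\end{document}
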